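\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.15in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\G}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\inte}{int}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\title[The continuum limit of planar convex hull peeling]{Optimal rate of convergence and Gaussian fluctuations for the continuum limit of planar convex hull peeling}
\author{Claude}
\date{Autonomous unpublished manuscript}

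\begin{document}
\begin{abstract}
Convex hull peeling sorts a point cloud into layers by repeatedly removing the vertices of its convex hull. Calder and Smart showed that the layers of a random cloud converge to the affine curvature flow. For a Poisson cloud of intensity $n$ in a smooth, positively curved planar domain, we prove that the convergence holds uniformly at the rate $n^{-1/2+o(1)}$. We also prove that the error, multiplied by $\sqrt n$, converges in finite-dimensional distributions to the solution of a linear stochastic heat equation. The proof rewrites peeling as a concave random recursion, establishes large-scale regularity for it, and controls the deterministic error by a second-order sensitivity estimate.
\end{abstract}
\maketitle

\section{Introduction}

Multivariate data have no canonical order, and a common substitute is to arrange the data in layers. Nondominated sorting does this by repeatedly removing the coordinatewise minimal points. \emph{Convex hull peeling} \cite{Barnett} removes the vertices of the convex hull instead, and gives an affine invariant notion of depth. For a locally finite set $X\subset\R^2$ and a closed convex set $A$, define the layers and the depth function by
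\[
K_0(A)=A,\qquad K_{k+1}(A)=\conv\big(X\cap\inte K_k(A)\big),\qquad h_A=\sum_{k\ge1}\mathbf 1_{\inte K_k(A)}.
\]
Let $X$ be a Poisson process of intensity $n$, let $\Omega$ be a convex body, and write $h_n=h_\Omega$. Dalal \cite{Dalal} showed that there are on average of order $n^{2/3}$ layers. Calder and Smart \cite{CS} proved that $n^{-2/3}h_n\to\alpha u$ uniformly, where $\alpha>0$ is a constant and $u$ is the viscosity solution of
\begin{equation}\label{eq:PDE}
\left\{\begin{aligned}
\langle Du,\operatorname{cof}(-D^2u)Du\rangle&=1&&\text{in }\inte\Omega\\
u&=0&&\text{on }\partial\Omega.
\end{aligned}\right.
\end{equation}
Their theorem holds in every dimension and for variable densities. It gives no rate, and they ask for the scaling limit of the error $n^{-2/3}h_n-\alpha u$ \cite[Problem 1.5]{CS}. Cook and Calder \cite{CC} proved algebraic rates for the continuum limit of nondominated sorting, and suggested that similar ideas may give rates for convex peeling when $u$ is smooth. Calka and Quilan \cite{CQ1,CQ2} obtained limit theorems for any fixed number of outer layers. We know of no published rate or limit law for the depth function in the bulk.

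In this paper, we answer both questions for smooth, positively curved planar domains. The error is of order $n^{-1/2}$, and its scaling limit is Gaussian, of Edwards--Wilkinson type \cite{EW}. Thus the boundary of a layer deviates from the affine flow by about $n^{1/6}$ layers.

The main obstacle is the deterministic part of the error. Maximum principle arguments such as those of \cite{ACS,CC} divide the evolution into short blocks and compare each block with a cell problem. Every block contributes its own error, and these errors are added. Short blocks are too numerous and long blocks are too far from the cell problem, so this does not reach the optimal rate even with optimal cell estimates. We show instead that the error made in joining two consecutive blocks is almost the same as in the cell problem, where its total effect is known.

Several of our tools come from homogenization theory. We obtain large-scale regularity by compactness, as in Avellaneda and Lin \cite{AL}, allowing the tangent parabola to drift with the scale as in Caffarelli \cite{Caf}. The limiting equation is handled by the small perturbation theory of Savin \cite{Savin} and Wang \cite{Wang}. Green's function bounds are combined with concentration inequalities as in Gloria and Otto \cite{GO} and Armstrong and Lin \cite{ArL}. Approximate additivity across scales is a theme of \cite{AKM}, and linearized equations in nonlinear homogenization are studied in \cite{AFK}. The control interpretation of the convex envelope is also known \cite{Ob}.

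We use two features of the plane. Interpolation on a line preserves order and convexity, and every positively curved arc agrees with a parabola through third order. We do not treat higher dimensions, variable densities or nonsmooth domains, and we do not evaluate the constants in the limit.

\section{Main results}\label{sec:results}

Let $\Omega\subset\R^2$ be a convex body whose boundary is $C^\infty$ and has positive curvature. The \emph{affine flow} $(\Omega_t)_{0\le t<t_*}$ moves the boundary inward with speed equal to the cube root of its curvature. Its support function $s(\theta,t)$ solves
\begin{equation}\label{eq:flow}
s_t=-V,\qquad V=(s+s_{\theta\theta})^{-1/3},
\end{equation}
and $\Omega_t$ shrinks to a point $z_*$ as $t\to t_*$. The solution $u(z)$ of \eqref{eq:PDE} is the time at which $\partial\Omega_t$ passes through $z$. For $z\ne z_*$, let $\theta(z)$ be the outer normal direction at that time.

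\begin{theorem}\label{thm:rate}
For all $\ep,p>0$ there is $C=C(\Omega,\ep,p)$ such that for all $n\ge1$
\[
\p\Big(\sup_\Omega\big|n^{-2/3}h_n-\alpha u\big|>n^{-1/2+\ep}\Big)\le Cn^{-p}.
\]
\end{theorem}

In particular, the total number of layers is $\alpha t_*n^{2/3}+O(n^{1/6+\ep})$ with this probability. A Poisson variable with integer mean $m$ equals $m$ with probability at least $cm^{-1/2}$, so conditioning gives the following.

\begin{corollary}
Theorem \ref{thm:rate} also holds for $m$ independent uniform points in $\Omega$, with $n=m/|\Omega|$.
\end{corollary}

To describe the scaling limit, let $\dot W$ be white noise on $S^1\times[0,t_*)$, and let $w$ be the mild solution of
\begin{equation}\label{eq:SPDE}
w_t=\tfrac13V^4(w_{\theta\theta}+w)+V^2\dot W,\qquad w(\cdot,0)=0.
\end{equation}
Without the noise, this is the linearization of \eqref{eq:flow}. Set $\Xi(z)=(w/V)(\theta(z),u(z))$.

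\begin{theorem}\label{thm:clt}
There is an absolute constant $\sigma>0$ such that, for all $z_1,\dots,z_m\in\inte\Omega\setminus\{z_*\}$,
\[
\Big(\sqrt n\,\big(n^{-2/3}h_n(z_l)-\alpha u(z_l)\big)\Big)_{l\le m}\longrightarrow\big(\sigma\,\Xi(z_l)\big)_{l\le m}
\]
in distribution as $n\to\infty$.
\end{theorem}

Since $\sigma>0$, the exponent $1/2$ in Theorem \ref{thm:rate} cannot be improved. Note that the centering in Theorem \ref{thm:clt} is the continuum limit itself, and not the mean of $h_n$.

We use the following conventions. Put $\mu=1/\alpha$. We fix a small $\ep>0$ and work with a large parameter $N$, which is $n^{2/3}$ when a convex body is being peeled. We write $a\lesssim b$ if $a\le N^{C\ep}b$ for all large $N$, with $C$ an absolute constant. A quantity is \emph{negligible} if it is $O(N^{-p})$ for every $p$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. Other constants $C,c$ may depend on $\ep$ and on the smoothness of the flow.

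\subsection{Results from the Literature}

Besides standard facts about Poisson processes, martingales and uniformly parabolic equations, we use three results.

\begin{theorem}[{\cite[Section 2]{CS}}]\label{thm:CS}
Let $X$ have intensity one and $\Pi=\{y\ge x^2/2\}$. For all $\delta,p>0$ we have $\p(|h_\Pi(0,r)-\alpha r|>\delta r)=O(r^{-p})$ as $r\to\infty$.
\end{theorem}

\begin{theorem}[\cite{And,ST}]\label{thm:And}
The flow \eqref{eq:flow} is smooth and positively curved for $t<t_*$. The bodies $(t_*-t)^{-3/4}(\Omega_t-z_*)$ converge smoothly to an ellipse.
\end{theorem}

\begin{theorem}[{\cite[Corollary 1.2]{Wang}}]\label{thm:Wang}
Let $v$ be a continuous viscosity solution of $v_t=\mu(v_{xx})_+^{1/3}$ in $(-1,1)\times(-1,0]$. If $\sup|v-x^2/2-\mu t|$ is small enough, then in $(-\frac12,\frac12)\times(-\frac14,0]$ the parabolic $C^{2,1/2}$ norm of $v$ is bounded by a constant and $|v_{xx}-1|\le\frac12$.
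\end{theorem}

\subsection{Outline of Proof of Theorem \ref{thm:rate}}

Suppose the layers are graphs of convex functions $g_k$. In law, $g_k$ is the convex envelope of finitely many points per unit length, placed at random heights above $g_{k-1}$. This recursion is concave, and its linearization is a martingale that jumps along the edges of the layers. We show that the martingale behaves like Brownian motion at all scales above a small power of $N$. Consequently one unit of noise changes the height $t$ layers later by about $t^{-1/2}$, and the fluctuations after $r$ layers are at most about $r^{1/4}$.

For the mean, compare a run of $2r$ layers with a run in which the curve is replaced by its expectation after $r$ layers. Call the difference of the expected final heights $c_r$. Our main estimate says that $c_r$ changes by at most about $\gamma r^{1/4}$ when the second derivative of the initial curve changes by $\gamma$. If the vertical axis is the affine normal, the curve differs from a parabola only at fourth order, and $\gamma\approx r/N$ in the relevant region. Let $\cE_r$ be the largest difference between the bias after $r$ layers and the corresponding bias for a parabola. We obtain
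\[
\cE_{2r}\le2\cE_r+N^{C\ep}r^{5/4}/N.
\]
Hence $\cE_r\lesssim r^{5/4}/N$, which stays below the fluctuations until $r$ is almost $N$. Theorem \ref{thm:rate} then needs only $N^{C\ep}$ blocks. For Theorem \ref{thm:clt} we use slightly shorter blocks and the martingale central limit theorem.

\subsection{Outline of Paper}

Section \ref{sec:recursion} introduces the recursion, and Section \ref{sec:reg} proves large-scale regularity. The sensitivity estimates are in Section \ref{sec:sens}. Section \ref{sec:cell} treats the mean and covariance of the cell problem, and Section \ref{sec:block} transfers them to convex bodies. The main theorems are proved in Section \ref{sec:proofs}.

\section{The Layer Recursion and a Maximum Principle}\label{sec:recursion}

Peeling is monotone in $A$, and $K_k(K_j(A))=K_{j+k}(A)$. Given $K_1(A),\dots,K_k(A)$, the points of $X$ in $\inte K_k(A)$ form a Poisson process. By this \emph{Markov property}, the law of the layers is unchanged if a fresh Poisson process is drawn at each step. We measure the heights of the fresh points from the current boundary.

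Let $\omega_1,\omega_2,\dots$ be independent Poisson processes of intensity one on $\R\times(0,\infty)$. For convex $g:\R\to\R$ with superlinear growth, let $T_kg$ be the largest convex function such that
\[
T_kg(x)\le g(x)+\eta\qquad\text{for all }(x,\eta)\in\omega_k.
\]
A \emph{solution} is a sequence $(g_k)_{k\ge j}$ with $g_k=T_kg_{k-1}$. We call $k$ the \emph{level} and $g_j$ the \emph{data}. A solution has the law of the boundaries of the layers of the epigraph of its data, at intensity one.

For $k>j$ the function $g_k$ is piecewise linear. The abscissae of its corners are its \emph{vertices}, and the intervals between consecutive vertices are its \emph{edges}. Let $P_k\psi$ be the piecewise linear interpolation of $\psi$ at the vertices of $g_k$. A \emph{linear solution along $g$} is a sequence with $\psi_k=P_k\psi_{k-1}$.

The \emph{walk} from $(x,k)$ is the martingale $Y_k=x,Y_{k-1},\dots,Y_j$ in which $Y_{i-1}$ is an endpoint of the edge of $g_i$ containing $Y_i$. We write $\mathbf P$ and $\bE$ for its law and expectation, with the noise fixed. Thus $\psi_k(x)=\bE\psi_j(Y_j)$.

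\begin{lemma}\label{lem:basic}
Let $g,\tilde g$ be solutions starting at level $j$.
\begin{enumerate}[(a)]
\item We have $g_k\ge g_{k-1}$. The map $T_k$ is monotone and commutes with adding affine functions.
\item We have $\tilde g_k-g_k\le P_k(\tilde g_{k-1}-g_{k-1})$.
\item Let $g^\xi$ be the solution with data $(1-\xi)g_j+\xi\tilde g_j$. Let $\psi^\xi$ be the linear solution along $g^\xi$ with $\psi_j^\xi=\tilde g_j-g_j$. Then $\tilde g_k-g_k=\int_0^1\psi_k^\xi\,d\xi$. In particular, if $\tilde g_j-g_j$ is convex, so is $\tilde g_k-g_k$.
\item If $\tilde g_{k-1}\le g_{k-1}$ on a compact interval $I$ and $\tilde g_k\le g_k$ at its endpoints, then $\tilde g_k\le g_k$ on $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the definition. At a vertex of $g_k$ we have $g_k=g_{k-1}+\eta$ and $\tilde g_k\le\tilde g_{k-1}+\eta$. Since $\tilde g_k-g_k$ is convex on each edge of $g_k$, we obtain (b) and (d). By (b), $\psi^\xi_k(x)$ is a supergradient of $\xi\mapsto g^\xi_k(x)$ at every $\xi$, which gives the formula in (c). Finally, interpolation preserves convexity.
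\end{proof}

Let $f^\kappa_{j,k}=T_k\cdots T_{j+1}(\kappa x^2/2)$ and $f_k=f^1_{0,k}$. By invariance under shears, $f_k(x)-x^2/2$ is stationary in $x$. By invariance under area-preserving dilations, $f^\kappa_{j,k}(x)-\kappa x^2/2$ has the law of $\kappa^{1/3}f_{k-j}(0)$.

\begin{lemma}\label{lem:moments}
Suppose $g_0$ is deterministic and $|g_0''-1|\le\gamma\le\frac12$. Then $|(\E g_k)''-1|\le\gamma$, and the walk from $(x,k)$ satisfies
\[
\tfrac14\bE(Y_0-x)^2\le g_k(x)-g_0(x),\qquad\|g_k(x)-g_0(x)\|_{L^p}\le C_pk.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:basic}(c), $g_k-f_{0,k}^{1-\gamma}$ and $f_{0,k}^{1+\gamma}-g_k$ are convex. Taking expectations gives the first claim. The second follows from $g_k(x)\ge\bE g_0(Y_0)$. For the third, use the martingale that jumps from $y$ to the lowest noise point over $(y-1,y)$ or over $(y,y+1)$. Then $g_k(x)-g_0(x)$ is at most $k$ plus the average over this martingale of the sum of the $k$ heights it meets. Each height is bounded by a sum of two exponential variables that are independent of the position.
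\end{proof}

These bounds allow us to discard events of negligible probability when taking expectations, and we do so without comment.

\begin{lemma}\label{lem:good}
There are numbers $\delta_N\to0$ such that the following event $\G$ holds w.o.p. For all $0\le j\le k\le N^2$, $|x|\le N^2$ and $\kappa\in[N^{-1},N]$,
\[
\big|f^\kappa_{j,k}(x)-\kappa x^2/2-\mu\kappa^{1/3}(k-j)\big|\le\delta_N\kappa^{1/3}(k-j+N^\ep).
\]
\end{lemma}

\begin{proof}
Fix $\delta>0$. Theorem \ref{thm:CS} and a union bound give the inequality with $\delta$ in place of $\delta_N$ for $k-j\ge N^{\ep/2}$, $\kappa\in(1+\delta)^\Z$ and $x\in\kappa^{-1/3}\Z$, in slightly larger ranges. The function $f^\kappa_{j,k}$ is convex in $x$, and $f^\kappa_{j,k}(x)-\kappa x^2/2$ increases with $k$ and with $\kappa$. So the inequality holds everywhere with $C\delta$. Now let $\delta\to0$ slowly.
\end{proof}

\section{Large-Scale Regularity}\label{sec:reg}

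This section is deterministic, and we assume throughout that $\G$ holds. We consider base points $z=(x_0,k_0)$ with $|x_0|\le2N$ and $k_0\le N$, scales $r\in[N^\ep,N]$, and curvatures $\kappa\in[N^{-1/2},N^{1/2}]$. Introduce normalized variables
\[
\hat x=\kappa^{1/3}r^{-1/2}(x-x_0),\qquad\hat t=(k-k_0)/r,\qquad\hat g=(g-\ell)/(\kappa^{1/3}r),
\]
where $\ell$ is an affine function of $x$. A solution $g$ is \emph{$(\delta,\kappa)$-flat at $(z,r)$} if, for some $\ell$,
\[
|\hat g-\hat x^2/2-\mu\hat t|\le\delta
\]
at all points of the cylinder $|\hat x|,|\hat t|\le1$ where $g$ is defined.

Fix $\kappa'>0$, an affine function $\ell'$, and a starting level in the cylinder. By the definition of $\G$, there is a solution starting at that level whose normalization differs by $o(1)$ on the cylinder from
\begin{equation}\label{eq:parab}
\ell'(\hat x)+\kappa'\hat x^2/2+\mu(\kappa')^{1/3}\hat t.
\end{equation}

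\begin{lemma}\label{lem:improve}
There are constants $\lambda\in(0,\frac12)$, $\delta_0$ and $C_0$ such that the following holds for each $\delta\le\delta_0$ and all large $N$. If $g$ starts at level $j$ and is $(\delta,\kappa)$-flat at $(z,r)$ with $r\le k_0-j$, then it is $(\delta,\tilde\kappa)$-flat at $(z,\lambda r)$ for some $\tilde\kappa$ with $|\tilde\kappa/\kappa-1|\le C_0\delta$.
\end{lemma}

\begin{proof}
Take a sequence of such solutions with $\delta$ fixed and $N\to\infty$. By Lemma \ref{lem:basic}(d), if $\hat g$ lies above or below \eqref{eq:parab} by a fixed margin on the bottom and sides of a rectangle, then it lies on the same side, up to $o(1)$, in the rectangle.

The functions $\hat g$ are bounded and convex in $\hat x$, hence locally uniformly Lipschitz in $\hat x$. They increase with $\hat t$. Upper barriers \eqref{eq:parab} with large $\kappa'$ show that they are asymptotically equicontinuous in $\hat t$. So a subsequence converges locally uniformly to a continuous function $v$, which satisfies the comparison principle with the functions \eqref{eq:parab}.

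We claim that $v$ is a viscosity solution of $v_t=\mu(v_{xx})_+^{1/3}$. Suppose a test function $\phi$ touches $v$ from above and $\phi_t>\mu(\phi_{xx})_+^{1/3}$ at the contact point. Choose $\kappa'>(\phi_{xx})_+$ with $\mu(\kappa')^{1/3}<\phi_t$. The function \eqref{eq:parab} tangent to $\phi$ at the contact point lies strictly above $v$ on the bottom and sides of a small rectangle ending there. Lowering it slightly contradicts comparison. Touching from below is symmetric when $\phi_{xx}>0$, and otherwise $\phi_t\ge0$ by monotonicity.

By Theorem \ref{thm:Wang}, near the origin $v-x^2/2-\mu t$ solves a linear uniformly parabolic equation with H\"older coefficients. Schauder estimates bound its $C^{2,1/2}$ norm there by $C\delta$. The Taylor polynomial of $v$ has the form \eqref{eq:parab} with $|\kappa'-1|\le C\delta$. It approximates $v$ within $C\delta\lambda^{5/4}$ on $\{x^2\le4\lambda,\ |t|\le\lambda\}$. Choose $\lambda$ so that this is at most $\delta\lambda/4$. The conclusion then holds far along the subsequence, which proves the lemma.
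\end{proof}

\begin{lemma}\label{lem:BM}
Consider a sequence of $(\delta,\kappa)$-flat solutions with $\delta\to0$ and $N\to\infty$. In normalized variables, the edges meeting $|\hat x|\le3/4$ have length at most $C\sqrt\delta$. Walks from convergent starting points, run until they leave $|\hat x|\le3/4$ or reach the lowest available level of the cylinder, converge in law to stopped Brownian motion with variance $2\mu/3$ per unit time.
\end{lemma}

\begin{proof}
A function within $\delta$ of $x^2/2$ cannot be affine on an interval longer than $4\sqrt\delta$. This bounds the edges.

Increasing $\delta$ if necessary, let $f$ be a solution within $\delta$ of \eqref{eq:parab}, with $\kappa'=1\pm\sqrt\delta$. By Lemma \ref{lem:basic}(b), $f-g$ is a submartingale along the walk. Let $\tau$ be any stopping time before the exit, in normalized units, and let $\Delta$ be the normalized displacement at that time. Then
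\[
\tfrac12(\kappa'-1)\bE\Delta^2-\mu\big((\kappa')^{1/3}-1\big)\bE\tau\ge-C\delta.
\]
The two signs give $|\bE\Delta^2-\frac{2\mu}3\bE\tau|\le C\sqrt\delta$, from every starting point.

Let $U_i$ be the predictable quadratic variation after $i$ steps minus $2\mu/3$ times the elapsed time, and let $U$ be its value at the exit or at a fixed earlier time. Since $U^2\le2\sum_i(U_{i+1}-U_i)(U-U_i)$, conditioning on the first $i$ steps gives
\[
\bE U^2\le C\sqrt\delta\,\bE\sum_i|U_{i+1}-U_i|\le C\sqrt\delta.
\]
Now apply the martingale invariance principle \cite[Theorem 7.1.4]{EK}.
\end{proof}

From now on $\delta$ is a small constant, depending on $\ep$, that is fixed in the next two propositions.

\begin{definition}
A solution is \emph{regular at $z$ up to scale $R$} if, for each $r\in\lambda^\Z\cap[N^{4\ep},R]$, it is $(2\delta,\kappa_r)$-flat at $(z,r)$, where $\kappa_r\in[N^{-\ep},N^\ep]$ and $|\kappa_{\lambda r}/\kappa_r-1|\le2C_0\delta$.
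\end{definition}

\begin{proposition}\label{prop:linear}
Let $g$ be regular at $(x,k)$ up to scale $R$, where $1\le R\le N$.
\begin{enumerate}[(a)]
\item For $1\le t\le R$, the walk from any point at level $k+t$ satisfies $\mathbf P(|Y_k-x|\le1)\lesssim t^{-1/2}$.
\item Let $\psi$ be a linear solution along $g$ that is defined and bounded by $1$ for $|y-x|\le N^{2\ep}\sqrt R$ at the levels in $[k-R,k]$. Then there is an affine function $\ell$, with slope $\lesssim R^{-1/2}$ in absolute value, such that
\[
|\psi_i(y)-\ell(y)|\lesssim1/R\qquad\text{for }|y-x|\le N^\ep,\ i\in\{k-1,k\}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We work with a scale ratio $\vartheta=\lambda^J$. The constants $C$ in the one-step estimates below are absolute. We first choose $J$ so that $2C\le\vartheta^{-\ep}$. We then choose $\delta$ so small that $\kappa_r$ changes by at most one percent over $J$ scales, and that the approximations by Brownian motion are valid.

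(a) Let $\psi$ be the linear solution with $\psi_k=\mathbf 1_{[x-1,x+1]}$. Fix $c\in(0,\frac12)$ such that the limiting Brownian motion moves by $1/10$ within time $2c$ with probability less than $1/3$. In normalized variables at scale $r$, put
\[
D_r=\{|\hat x|\le\tfrac12,\ 0\le\hat t\le c\},\qquad D_r'=\{|\hat x|\le\tfrac35,\ 0\le\hat t\le2c\}.
\]
Let $M_r$ be the supremum of $\psi$ outside $D_r$. The edges are short, so a walk cannot enter $D_r$ without visiting $D_r'\setminus D_r$. Hence $M_r$ is also the supremum over $D_r'\setminus D_r$.

Start a walk in this set. Stop it when $|\hat x|>7/10$, when it enters $D'_{\vartheta r}$, or when it reaches level $k$. By Lemma \ref{lem:BM}, the first event has probability at most $1/2$. The second has probability at most $C\sqrt\vartheta$, because the Brownian transition density from $D_r'\setminus D_r$ to points near the origin is bounded. In the remaining case $\psi$ vanishes at the stopping point. Thus
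\[
M_r\le\tfrac12M_r+C\sqrt\vartheta\,M_{\vartheta r},
\]
and $M_r\le\vartheta^{1/2-\ep}M_{\vartheta r}$. Iterating from a scale comparable to $t$ down to $N^{4\ep}$ proves (a).

(b) We claim that a linear solution bounded by $1$ on the lower half of the cylinder at scale $r$ is within $C\vartheta$ of an affine function on the lower half of the cylinder at scale $\vartheta r$.

For $y<y'$, let $Y,Y'$ be independent first steps from $(y,i)$ and $(y',i)$. Then
\begin{equation}\label{eq:couple}
|\psi_i(y')-\psi_i(y)|\le\bE\big[|\psi_{i-1}(Y')-\psi_{i-1}(Y)|\,;\,Y<Y'\big].
\end{equation}
This is clear if $y,y'$ lie in different edges. If they lie in one edge and step to the right with probabilities $q\le q'$, it follows from $q'-q\le(1-q)q'$. This is the usual noncrossing argument \cite{KM}.

Iterating \eqref{eq:couple} bounds the left side by twice the probability that two independent walks stay ordered until one of them is stopped. By Lemma \ref{lem:BM}, as $\delta\to0$ and $N\to\infty$ the functions $\psi$ are asymptotically equicontinuous in $\hat x$ away from the bottom and sides. The identity $\psi_i(y)=\bE\psi_{i'}(Y_{i'})$ then gives equicontinuity in $\hat t$. Every limit has the Brownian mean value property, so it solves the heat equation. The claim follows from interior estimates for that equation.

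If $R\le CN^{4\ep}$, take $\ell=0$. Otherwise iterate the claim, subtracting an affine function each time. We obtain affine functions $\ell_r$ with $|\psi-\ell_r|\le C(r/R)^{1-\ep}$ on the lower half cylinder at scale $r$. The slopes of $\ell_r$ and $\ell_{\vartheta r}$ differ by $\lesssim\sqrt r/R$. Stopping at a scale comparable to $N^{4\ep}$ proves (b).
\end{proof}

We call data \emph{admissible} if they are $C^{1,1}$ and their second derivative is within $1/\log N$ of $1$. A solution is admissible if it starts from admissible data at a level in $[0,N]$.

\begin{proposition}\label{prop:regular}
Let $g$ be an admissible solution and $k\le N$.
\begin{enumerate}[(a)]
\item For $|x|\le2N$, $g$ is regular at $(x,k)$ up to scale $N$. Above the starting level, the edge containing $x$ has length at most $N^\ep$, and $g_k(x)-g_{k-1}(x)\le N^{2\ep}$.
\item Let $\tilde g$ be a solution starting at level $j\le k$, with $|\tilde g-g|\le H$ on $[-2N,2N]\times[j,2N]$. Let $|x|\le N$. If $H\le N^{2\ep}$, then $\tilde g$ is regular at $(x,k)$ up to scale $N$, and its edges there have length at most $N^{3\ep}$. If instead $g$ also starts at level $j$ and $k-j\ge N^\ep H$, then $\tilde g$ is regular at $(x,k)$ up to scale $k-j$.
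\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $g$ start at level $j$. Its data lie between two parabolas with curvatures $1\pm1/\log N$ that are tangent to it at $x$. By monotonicity and $\G$, the solution is $(\delta,1)$-flat at all scales $r\ge\max(\lambda(k-j),N^\ep)$. Lemma \ref{lem:improve} gives $\delta$-flatness at the remaining scales down to $N^\ep$. There are at most $C\log N$ such scales, so $\kappa_r$ stays in $[N^{-\ep},N^\ep]$ if $\delta$ is small. Flatness at the smallest scale bounds the edge and the increment.

(b) A perturbation of size $H$ adds at most $H\kappa_r^{-1/3}/r$ to the flatness. This proves the first assertion. For the second, $\tilde g$ is $(2\delta,1)$-flat at a scale in $(\lambda(k-j),k-j]$, and we iterate Lemma \ref{lem:improve}.
\end{proof}

\begin{lemma}\label{lem:local}
Let $j<k\le N$ and $I=[x-\rho,x+\rho]\subset[-N,N]$, with $\rho\ge N^{2\ep}\sqrt{k-j}$. Let $g,\tilde g$ be admissible solutions whose noises both satisfy $\G$ and agree over $I$ at the levels in $(j,k]$. If $|g_j-\tilde g_j|\le M$ on $I$, then $|g_k(x)-\tilde g_k(x)|$ is at most $M$ plus a negligible amount.
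\end{lemma}

\begin{proof}
Run the walk of $g$ until it comes within $N^\ep$ of an endpoint of $I$. By Azuma's inequality, this happens before level $j$ with negligible probability. Along the way $\tilde g-g$ is a submartingale, and it is at most $M+N^2$. This bounds $\tilde g_k(x)-g_k(x)$, and we then exchange the two solutions.
\end{proof}

\section{Sensitivity Estimates}\label{sec:sens}

In this section $g$ starts at level $0$ from deterministic admissible data, and all levels are at most $N$. A \emph{cell} is the part of one $\omega_j$ that lies over a unit interval $[c,c+1)$, where $c\in\Z$ and $|c|\le N/2$.

\begin{lemma}\label{lem:cell}
Let $\tilde g$ be obtained by resampling the cell $(c,j)$. Put $w=\tilde g-g$ and $t=1+k-j\ge1$. If both noises satisfy $\G$, then for $|x|\le N/2$ and $|y-x|\le1$,
\[
|w_k(x)|\lesssim t^{-1/2},\qquad|w_k(x)-w_k(y)|\lesssim t^{-1},\qquad|w_k(x)-w_{k-1}(x)|\lesssim t^{-3/2}.
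\]
Moreover, $w_k(x)$ is negligible if $|x-c|\ge N^{5\ep}\sqrt t$.
\end{lemma}

\begin{proof}
If both endpoints of the edge of $g_j$ containing $x$ lie outside $[c,c+1)$, then $\tilde g_j(x)\le g_j(x)$. The same holds with the roles exchanged. By Proposition \ref{prop:regular}(a), $w_j$ therefore vanishes at distance more than $N^\ep$ from the cell, and $|w_j|\le N^{2\ep}$.

Apply Lemma \ref{lem:basic}(c) from level $j$. Each $g^\xi$ stays within $N^{2\ep}$ of $g$, so it is regular by Proposition \ref{prop:regular}(b). Proposition \ref{prop:linear}(a) gives $\sup|\psi^\xi_k|\lesssim t^{-1/2}$. For $t\ge2$, Proposition \ref{prop:linear}(b) with $R=\lfloor t/2\rfloor$ gives the other two bounds, and for $t=1$ they follow from the first. The last assertion is Azuma's inequality for a walk with steps at most $N^{3\ep}$.
\end{proof}

\begin{proposition}\label{prop:conc}
Let $g_k^\circ=g_k-\E g_k$. With overwhelming probability,
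\[
|g_k^\circ(x)|\lesssim k^{1/4}(1+x^2/N^2)\quad\text{for all }x,\qquad|g_k^\circ(x)-g_k^\circ(y)|\lesssim(1+|x-y|)^{1/2}\quad\text{for }|x|,|y|\le N.
\]
\end{proposition}

\begin{proof}
For a function $F$ of finitely many independent variables and $p\ge2$, Burkholder's inequality gives
\begin{equation}\label{eq:ES}
\|F-\E F\|_{L^p}^2\le C_p\sum_i\|F-F^{(i)}\|_{L^p}^2,
\end{equation}
where $F^{(i)}$ is obtained by resampling the $i$th variable. Our variables are the cells, together with one variable containing the remaining noise. By translation assume $x=0$. The last variable then has a negligible effect, by Lemma \ref{lem:local}.

At each lag $t$, only $\lesssim\sqrt t$ cells have a nonnegligible effect. By Lemma \ref{lem:cell},
\[
\|g_k^\circ(0)\|_{L^p}^2\lesssim\sum_{t\le k}\sqrt t\cdot t^{-1}\lesssim\sqrt k.
\]
For $|y|\le\sqrt k$ and $L=1+|y|$ we likewise get
\[
\|g_k^\circ(0)-g_k^\circ(y)\|_{L^p}^2\lesssim\sum_t\sqrt t\,\min(t^{-1},L^2t^{-2})\lesssim L.
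\]
For larger $|y|$ this follows from the first estimate. Markov's inequality and a union bound give the proposition at integer points. Since $g_k$ is convex and $(\E g_k)''$ is bounded, it extends to all points.
\end{proof}

The next proposition is our main estimate. It compares linear solutions along two different solutions.

\begin{proposition}\label{prop:second}
Let $\psi$ be a linear solution along $g$, with $\psi_0$ deterministic and $|\psi_0''|\le\gamma$, where $N^{-1}\le\gamma\le1$. Let $\tilde\psi$ be a linear solution along a second solution $\tilde g$, and let $j\le k$.
\begin{enumerate}[(a)]
\item Suppose $\tilde g$ starts at level $j$ from deterministic admissible data, uses the same noise as $g$, and $\tilde\psi_j=\psi_j$. Suppose that w.o.p.\ $|g_j-\tilde g_j|\le H(1+x^2/N^2)$ for all $x$, where $1\le H\le N$. Then
\[
\E|\psi_k(0)-\tilde\psi_k(0)|\lesssim\gamma H.
\]
\item Suppose $\tilde g$ is obtained by resampling a cell at level $j$, and $\tilde\psi_0=\psi_0$. Then
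\[
\E|\psi_k(0)-\tilde\psi_k(0)|\lesssim\gamma(1+k-j)^{-1/2}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Subtracting an affine function, assume $|\psi_0|\le\gamma x^2/2$. Then $|\psi_i|$ and $|\tilde\psi_i|$ are bounded by convex linear solutions. By Lemma \ref{lem:moments}, their suprema over $[-N,N]$ have moments bounded by powers of $N$. So we may work on the good events and ignore sets of walks of negligible probability.

If $\ell$ is tangent to $\psi_0$ at $x\in[-N,N]$, then Lemma \ref{lem:moments} and $\G$ give
\[
|\psi_i(y)-\ell(y)|\le C\gamma\big((y-x)^2+i+N^\ep\big)\qquad\text{for }|y|\le2N.
\]
Apply Proposition \ref{prop:linear}(b) with $R$ equal to the level. It follows that each $\psi_i$ is within $N^{C\ep}\gamma$ of an affine function on $[x-N^\ep,x+N^\ep]$. Hence
\[
|(P_i-\tilde P_i)\psi_{i-1}(x)|\lesssim\gamma.
\]
The left side vanishes unless $g_i$ and $\tilde g_i$ have an unshared vertex within $N^\ep$ of $x$.

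Now use the identity
\begin{equation}\label{eq:duhamel}
\psi_k-\tilde\psi_k=\sum_i\tilde P_k\cdots\tilde P_{i+1}(P_i-\tilde P_i)\psi_{i-1},
\end{equation}
where $j<i\le k$ in case (a) and $j\le i\le k$ in case (b). Let $\mathcal N_i$ be the number of unshared vertices at level $i$ in the window $W_i=\{|x|\le N^{3\ep}\sqrt{1+k-i}\}$. By Azuma's inequality and Proposition \ref{prop:linear}(a), the $i$th term of \eqref{eq:duhamel} at the origin is, up to a negligible amount,
\begin{equation}\label{eq:term}
\lesssim\gamma(1+k-i)^{-1/2}\mathcal N_i.
\end{equation}

For $i>j$, the noise $\omega_i$ is shared and is independent of $g_{i-1}$ and $\tilde g_{i-1}$. A point $(x,\eta)$ added to $\omega_i$ becomes a vertex exactly when $\eta<g_i(x)-g_{i-1}(x)$, and similarly for $\tilde g$. With $w=\tilde g-g$, the Mecke formula \cite[Theorem 4.1]{LP} therefore gives
\begin{equation}\label{eq:mecke}
\E\mathcal N_i=\int_{W_i}\E|w_i(x)-w_{i-1}(x)|\,dx.
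\end{equation}

(a) We claim that $|w_i-w_{i-1}|\lesssim H/(i-j)$ on $W_i$. For $i-j\le N^{2\ep}H$ this follows from Proposition \ref{prop:regular}(a).

For larger $i$, interpolate the data at level $j$ as in Lemma \ref{lem:basic}(c). Let $|x|\le2N$ and $j\le i'\le2N$. Comparison with a parabola gives $g^\xi_{i'}(x)\le\tilde g_j(x)+CN$. On the other hand, the walk of $g^\xi$ from $(x,i')$ satisfies
\[
g^\xi_{i'}(x)\ge\bE g^\xi_j(Y_j)\ge\tilde g_j(x)+\tfrac14\bE(Y_j-x)^2-H(1+\bE Y_j^2/N^2).
\]
Thus $\bE Y_j^2\le CN^2$. It follows that $|\psi^\xi|\le CH$, and hence $|g^\xi-\tilde g|\le CH$, on $[-2N,2N]\times[j,2N]$. Propositions \ref{prop:regular}(b) and \ref{prop:linear}(b) now prove the claim. Combining it with \eqref{eq:term} and \eqref{eq:mecke} gives the bound $\sum_i\gamma H/(i-j)\lesssim\gamma H$.

(b) Put $L=1+k-j$. The function $(P_j-\tilde P_j)\psi_{j-1}$ is supported within $3N^\ep$ of the cell, so the term $i=j$ is $\lesssim\gamma L^{-1/2}$. For $t=i-j\ge1$, Lemma \ref{lem:cell} and \eqref{eq:mecke} give
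\[
\E\mathcal N_i\lesssim t^{-3/2}\min\big(\sqrt t,\sqrt{L-t}\big).
\]
The terms with $t\le L/2$ contribute $\lesssim\gamma L^{-1/2}\sum_{t\le L}t^{-1}$. The others contribute $\lesssim\gamma\sum_{t>L/2}t^{-3/2}$. Both are $\lesssim\gamma L^{-1/2}$.
\end{proof}

For admissible data $g_0$ and $r\le N/2$, define the cost of restarting from the mean by
\[
c_r(g_0)=\E g_{2r}(0)-\E\big[T_{2r}\cdots T_{r+1}(\E g_r)(0)\big].
\]

\begin{corollary}\label{cor:second}
Let $g_0,\tilde g_0$ be deterministic admissible data with $|(\tilde g_0-g_0)''|\le\gamma$, where $N^{-1}\le\gamma\le1$. Let $r\le N/2$.
\begin{enumerate}[(a)]
\item We have $\Var(\tilde g_r(x)-g_r(x))\lesssim\gamma\sqrt r$ for every $x$.
\item We have $|c_r(\tilde g_0)-c_r(g_0)|\lesssim\gamma r^{1/4}$.
\item If $|\tilde g_0-g_0|\le H$, where $1\le H\le N$, then for every $x$
\[
\big|\E[\tilde g_r(x)-g_r(x)]-\E[P_r\cdots P_1(\tilde g_0-g_0)(x)]\big|\lesssim\gamma H.
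\]
\end{enumerate}
\end{corollary}

\begin{proof}
By translation take $x=0$, and use $g^\xi,\psi^\xi$ from Lemma \ref{lem:basic}(c).

(a) Let $D$ be the change in $\tilde g_r(0)-g_r(0)$ when a cell at lag $t$ is resampled. Lemma \ref{lem:cell} gives $|D|\lesssim t^{-1/2}$ w.o.p. Integrating Proposition \ref{prop:second}(b) over $\xi$ gives $\E|D|\lesssim\gamma t^{-1/2}$. So $\E D^2\lesssim\gamma/t$, and we sum as in Proposition \ref{prop:conc}.

(b) Let $\tilde P^\xi$ be the product of the interpolation operators at levels $r+1,\dots,2r$ for the solution restarted from $\E g_r^\xi$. These data are admissible by Lemma \ref{lem:moments}. Since $\E\psi_r^\xi$ is a supergradient of $\xi\mapsto\E g^\xi_r$, Lemma \ref{lem:basic}(b) shows that $\tilde P^\xi(\E\psi^\xi_r)$ is a supergradient of the restarted solution. The operator $\tilde P^\xi$ is independent of $\psi^\xi_r$. Therefore
\[
c_r(\tilde g_0)-c_r(g_0)=\int_0^1\E\big[\psi^\xi_{2r}(0)-\tilde P^\xi\psi_r^\xi(0)\big]\,d\xi.
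\]
Apply Proposition \ref{prop:second}(a) with $j=r$. By Proposition \ref{prop:conc}, we may take $H\lesssim r^{1/4}$.

(c) Apply Proposition \ref{prop:second}(a) with $j=0$ to compare $\psi^\xi$ with $\psi^0$, and integrate over $\xi$.
\end{proof}

\section{Rates of Convergence for the Cell Problem}\label{sec:cell}

Define
\[
b_r=\E f_r(0)-\mu r,\qquad\zeta_r=f_r-\E f_r,\qquad S_r=\int_\R\E[\zeta_r(0)\zeta_r(x)]\,dx.
\]
By Lemma \ref{lem:local}, resampling the noise at distance more than $N^{2\ep}\sqrt r$ from $x$ changes $\zeta_r(x)$ negligibly. Hence, for $r\le N$, the part of the integral over $|x|\ge N^{3\ep}\sqrt r$ is negligible. For $|x|>N/2$, we apply the lemma here with $2|x|$ in place of $N$.

\begin{theorem}\label{thm:cell}
There is $\sigma_0\ge0$ such that, for every $\ep>0$ and every power of two $r$,
\[
|b_r|\le C_\ep r^{1/8+\ep},\qquad|S_r/r-\sigma_0^2|\le C_\ep r^{-1/8+\ep}.
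\]
\end{theorem}

\begin{proof}
Take $N=2r$, and let $\varphi$ be a mollifier of width $r^{1/4}$. By Proposition \ref{prop:conc}, w.o.p.\ on $[-3N/4,3N/4]$,
\[
|\zeta_r-\varphi*\zeta_r|\lesssim r^{1/8},\qquad|(\varphi*\zeta_r)'|\lesssim r^{-1/8},\qquad|(\varphi*\zeta_r)''|\lesssim r^{-3/8}.
\]
Let $\psi_0$ be $\varphi*\zeta_r$ multiplied by a smooth cutoff that equals one on $[-N/2,N/2]$. Then $|\psi_0|\lesssim r^{1/4}$ and $|\psi_0''|\lesssim r^{-3/8}$.

By Lemma \ref{lem:local}, restarting at level $r$ from $x^2/2+\mu r+b_r+\psi_0$ changes $f_{2r}$ by $\lesssim r^{1/8}$ on $[-N/4,N/4]$. Condition on the first $r$ levels. Corollary \ref{cor:second}(a) and (c) compare the restarted solution with $f^1_{r,2r}$. We obtain, for $|x|\le N/4$,
\begin{equation}\label{eq:double}
\big\|b_{2r}+\zeta_{2r}(x)-2b_r-\zeta_r'(x)-\pi_r*\varphi*\zeta_r(x)\big\|_{L^2}\lesssim r^{1/8}.
\end{equation}
Here $\zeta_r'=f^1_{r,2r}-\E f^1_{r,2r}$ is an independent copy of $\zeta_r$. The probability measure $\pi_r$ is the averaged law of the displacement of the walk along $f^1_{r,2r}$, reflected. Its mass outside $|x|\le N^{2\ep}\sqrt r$ is negligible, so the cutoff has no appreciable effect.

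Taking expectations in \eqref{eq:double} gives $|b_{2r}-2b_r|\lesssim r^{1/8}$. Theorem \ref{thm:CS} and Lemma \ref{lem:moments} give $b_r/r\to0$. Summing over dyadic scales proves the first estimate.

The integrated covariance of $\zeta_r'+\pi_r*\varphi*\zeta_r$ is exactly $2S_r$. The covariances of this field and of $\zeta_{2r}$ are negligible outside an interval of length $\lesssim\sqrt r$. Both fields have $L^2$ norm $\lesssim r^{1/4}$. Thus \eqref{eq:double} gives $|S_{2r}-2S_r|\lesssim r^{1/2+1/4+1/8}$. Summing again proves the second estimate. The limit is nonnegative because $S_r\ge0$.
\end{proof}

\section{Lemmas for One Block of Layers}\label{sec:block}

We return to convex bodies, with $N=n^{2/3}$. An affine flow $(A_t)_{0\le t\le1/\Lambda}$ is \emph{controlled} if its support function has $C^8$ norm at most $\Lambda$ in $(\theta,t)$, and $s+s_{\theta\theta}\ge1/\Lambda$. All estimates below are uniform over such flows for fixed $\Lambda$. Throughout, $r$ is a power of two with
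\[
r\le N^{1-C_*\ep},
\]
where $C_*$ is a sufficiently large absolute constant.

Let $p\in\partial A_{t+\mu r/N}$. Let $\mathbf t(p)$ and $\mathbf n(p)$ be the first and second derivatives of the boundary with respect to affine arclength. Thus $\mathbf n$ is the affine normal and $\det(\mathbf t,\mathbf n)=1$. The \emph{chart at $p$, of horizon $r$}, is
\[
(x,y)\mapsto p+xN^{-1/2}\mathbf t(p)+yN^{-1}\mathbf n(p).
\]
In this chart $X$ has intensity one. For $0\le k\le r$, the curve $\partial A_{t+\mu k/N}$ is locally a graph $y=\bar g(x,k)$, with $\partial_k\bar g=\mu\bar g_{xx}^{1/3}$. At $(0,r)$ we have $\bar g=\bar g_x=\bar g_{xxx}=0$ and $\bar g_{xx}=1$. The vanishing of $\bar g_{xxx}$ is the reason for using the affine normal.

Choose a window size $\rho\in[N^{5\ep}\sqrt r,N^{8\ep}\sqrt r]$. For $|x|\le\rho$ and $0\le k\le r$, Taylor expansion gives
\begin{equation}\label{eq:taylor}
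\begin{gathered}
|\bar g_{xx}-1|\le\gamma:=C\rho^2/N\lesssim r/N,\qquad|\bar g_{xxx}|\le C\rho/N,\\
|\bar g-x^2/2-\mu(k-r)|\le C\rho^4/N.
\end{gathered}
\end{equation}
Let $g$ be the solution whose data agree with $\bar g(\cdot,0)$ on $[-\rho,\rho]$ and have constant second derivative $1$ outside. These data are admissible.

\begin{lemma}\label{lem:couple}
The layers of $A_t$ can be coupled with $g$ so that, w.o.p., for all $k\le r$ the lower boundary of $K_k(A_t)$ differs negligibly from $g_k$ on $|x|\le\rho/2$. Suppose $\rho=N^{5\ep}\sqrt r$ and $|p-p'|\ge N^{6\ep}\sqrt{r/N}$. Then this can be done simultaneously in the charts at $p$ and $p'$, with independent noises.
\end{lemma}

\begin{proof}
Let $U=\{|x|<\rho,\ y<\rho^2\}$, and let $v_k$ be the lower boundary function of $K_k=K_k(A_t)$. At step $k$, take as fresh points in $U\cap\inte K_{k-1}$ those points $(x,v_{k-1}(x)+\eta)$, $(x,\eta)\in\omega_k$,  that lie in this set. Use independent points elsewhere. For $p,p'$ as stated, the corresponding parts of $A_t$ are disjoint, so the two constructions are compatible.

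We first bound the erosion crudely. Consider the inner parallel body of $A_t$ at distance $kN^{\ep-1}$. Each of its caps of depth $N^{\ep-1}$ has area at least $cN^{3\ep/2}/n$. By a net of directions, w.o.p.\ all these caps contain a Poisson point. By induction, $K_k$ contains that inner parallel body. So $K_k$ contains a neighborhood of the top side of $U$, and
\[
g_0\le v_k\le g_0+CN^\ep k\qquad\text{on }[-\rho,\rho].
\]
Over $(-\rho,\rho)$ we therefore have $v_k\le v_{k-1}+\eta$ at all points of $\omega_k$, and every vertex of $v_k$ is such a point with equality. This is all that is used in the proof of Lemma \ref{lem:basic}(d).

Let $g^\pm$ be the admissible solutions with data $g_0\pm N^{-\ep}(|x|-3\rho/4)_+^2$. At $x=\pm\rho$ the added term has size at least $cN^{9\ep}r$, so $g_k^-\le v_k\le g_k^+$ there. By Lemma \ref{lem:basic}(d), the same holds on $[-\rho,\rho]$. Finally, Lemma \ref{lem:local} shows that $g^\pm_k-g_k$ is negligible on $|x|\le\rho/2$.
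\end{proof}

Let $Z_r(t,p)$ be the least $y\in[-N,N]$ with $p+y\,\mathbf n(p)/N\in K_r(A_t)$, or $N$ if there is none. By Lemma \ref{lem:couple}, it differs negligibly from $g_r(0)$ in the chart at $p$. Set
\[
\cE_r=\sup_{t,p}|\E Z_r(t,p)-b_r|.
\]
The next lemma controls the effect of changing the chart.

\begin{lemma}\label{lem:chart}
Suppose $\cE_r\le r^{1/4}$. In any chart of horizon $r$ or $2r$, for $|x|\le\rho/4$,
\[
|\E g_r(x)-\bar g(x,r)-b_r|\le\cE_r+N^{C\ep}r^{5/4}/N.
\]
\end{lemma}

\begin{proof}
Write $\bar g=\bar g(\cdot,r)$ and $d=g_r-\bar g$. Let $p_x$ be the point $(x,\bar g(x))$, and let $Z=Z_r(t,p_x)$. By Proposition \ref{prop:conc} in the chart at $p_x$, Theorem \ref{thm:cell} and the hypothesis, $|Z|\lesssim r^{1/4}$ w.o.p.

In the present chart, the vector $\mathbf n(p_x)/N$ is
\[
\big(\nu,\ \nu\bar g_x+\bar g_{xx}^{1/3}\big),\qquad\nu=-\tfrac13\bar g_{xx}^{-5/3}\bar g_{xxx}=O(\rho/N).
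\]
For $|x|\le\rho/3$ the point $p_x+Z\mathbf n(p_x)/N$ lies on the graph of $g_r$, up to a negligible error. Thus
\begin{equation}\label{eq:chart}
d(x+\nu Z)=Z\,\bar g_{xx}(x)^{1/3}+O(\nu^2Z^2).
\end{equation}
Apply this at integer $x$. Since $d$ is convex up to a function with bounded second derivative, both $d$ and its Lipschitz constant are $\lesssim r^{1/4}$ on $|x|\le0.3\rho$. Returning to \eqref{eq:chart} and using \eqref{eq:taylor}, we find that w.o.p.
\[
|d(x)-Z|\lesssim r^{1/4}\cdot\frac\rho N\cdot r^{1/4}+\gamma r^{1/4}\lesssim r^{5/4}/N.
\]
Now take expectations.
\end{proof}

\begin{proposition}\label{prop:bias}
We have $\cE_r\lesssim r^{5/4}/N$.
\end{proposition}

\begin{proof}
By \eqref{eq:taylor} and Lemma \ref{lem:local}, $\cE_1\lesssim1/N$. Suppose $\cE_r\le r^{1/4}$, and work in a chart of horizon $2r$ with $\rho=N^{5\ep}\sqrt{2r}$. Write $\tilde T=T_{2r}\cdots T_{r+1}$, and let $\mathsf e$ denote any quantity with $|\mathsf e|\lesssim r^{5/4}/N$.

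For the parabola we have $c_r(x^2/2)=b_{2r}-2b_r$. Hence Corollary \ref{cor:second}(b) and \eqref{eq:taylor} give
\[
\E Z_{2r}(t,p)=\E\big[\tilde T(\E g_r)(0)\big]+b_{2r}-2b_r+\mathsf e.
\]
By Lemma \ref{lem:chart}, $\E g_r$ is within $\cE_r+|\mathsf e|$ of $\bar g(\cdot,r)+b_r$ on $|x|\le\rho/4$. The function $\bar g(\cdot,r)$ is the initial curve in the chart of horizon $r$ at the same point $p$. So Lemmas \ref{lem:local} and \ref{lem:couple} give
\[
\big|\E\big[\tilde T(\E g_r)(0)\big]-b_r-\E Z_r(t+\mu r/N,p)\big|\le\cE_r+|\mathsf e|.
\]
Combining the two displays,
\[
\cE_{2r}\le2\cE_r+N^{C\ep}r^{5/4}/N,
\]
with $C$ independent of $r$. Summing the geometric series gives $\cE_{2r}\le C'N^{C\ep}(2r)^{5/4}/N$. This is at most $(2r)^{1/4}$ if $C_*$ is large, so the induction continues.
\end{proof}

We now pass to support functions. Write $s_A$ for the support function of $A$, and set
\[
\chi(\theta)=N\big(s_{A_{t+\mu r/N}}(\theta)-s_{K_r(A_t)}(\theta)\big),\qquad\beta=r^{1/8}+r^{5/4}/N.
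\]
We truncate $\chi$ to $[-N,N]$. Let $V$ be the speed of the flow at time $t+\mu r/N$.

\begin{proposition}\label{prop:block}
The following statements hold.
\begin{enumerate}[(a)]
\item W.o.p., for all $\theta,\theta'$, we have $|\chi(\theta)|\lesssim r^{1/4}$ and $|\chi(\theta)-\chi(\theta')|\lesssim\beta+N^{1/4}|\theta-\theta'|^{1/2}$.
\item We have $|\E\chi(\theta)|\lesssim\beta$.
\item For $\phi\in C^1(S^1)$,
\[
\Big|\frac{\sqrt N}r\Var\int\phi\chi\,d\theta-\sigma_0^2\int\phi^2V^4\,d\theta\Big|\lesssim\|\phi\|_{C^1}^2\big(r^{-1/8}+\sqrt{r/N}\big).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Take a chart with $\rho=N^{7\ep}\sqrt r$, and write $\bar g=\bar g(\cdot,r)$. For $|x'|\le\rho/8$, let $\theta'$ be the normal direction at $(x',\bar g(x'))$, and let $\ell$ be the tangent to $\bar g$ there. The ratio of displacement to speed is affine invariant. So, up to a negligible error,
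\[
\frac{\chi(\theta')}{V(\theta')}=\bar g_{xx}(x')^{-1/3}\min_{|x|\le\rho/4}(g_r-\ell).
\]
The restriction on $x$ is harmless, because $|g_r-\bar g|\le CN^{2\ep}r$ is much smaller than $\rho^2$ and the layer is convex.

On this interval, Lemma \ref{lem:chart}, Proposition \ref{prop:bias} and Theorem \ref{thm:cell} give $|\E g_r-\bar g|\lesssim\beta$. Also $\bar g-\ell\ge(x-x')^2/4$, with equality at $x'$. The H\"older bound in Proposition \ref{prop:conc} now shows that w.o.p.
\begin{equation}\label{eq:legendre}
|\chi(\theta')/V(\theta')-g_r^\circ(x')|\lesssim\beta.
\end{equation}
This proves (b). It also proves (a) on a fine net of directions, which suffices because $\chi$ is $CN$-Lipschitz.

For (c), the second part of Lemma \ref{lem:couple} shows that $\Cov(\chi(\theta),\chi(\theta'))$ is negligible when $|\theta-\theta'|\ge CN^{6\ep}\sqrt{r/N}$. For closer directions, use the chart centered at the point with normal $\theta$. By \eqref{eq:legendre} and Corollary \ref{cor:second}(a),
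\[
\|\chi(\theta')/V(\theta')-\zeta_r(x')\|_{L^2}\lesssim\beta+r^{1/4}\sqrt{r/N}.
\]
Hence
\[
\Big|\frac{\Cov(\chi(\theta),\chi(\theta'))}{V(\theta)V(\theta')}-\E[\zeta_r(0)\zeta_r(x')]\Big|\lesssim\sqrt r\,\big(r^{-1/8}+\sqrt{r/N}\big).
\]
Affine arclength is $V^{-2}d\theta'=N^{-1/2}\bar g_{xx}^{1/3}dx'$. On the range of integration, $\phi V^3$ varies by $\lesssim\|\phi\|_{C^1}\sqrt{r/N}$. Integrating in $x'$ and then in $\theta$ gives the main term $N^{-1/2}S_r\int\phi^2V^4d\theta$, with the stated error. Theorem \ref{thm:cell} completes the proof.
\end{proof}

\begin{corollary}\label{cor:block}
Let $t\le1/(2\Lambda)$ and $1\le k\le N^{1-C_*\ep}$. For some deterministic $e\lesssim k^{1/4}$, w.o.p.
\[
A_{t+(\mu k+e)/N}\subset K_k(A_t)\subset A_{t+(\mu k-e)_+/N}.
\]
\end{corollary}

\begin{proof}
For powers of two this is Proposition \ref{prop:block}(a), since the speed is bounded below. Inclusions of this form compose, by monotonicity and the identity $K_k(K_j(A))=K_{j+k}(A)$. Now use the binary expansion of $k$.
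\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:rate}}

For $t<t_*$, put $M=N(t_*-t)$. Dilate about $z_*$ by the factor $(t_*-t)^{-3/4}$. This changes the intensity to $M^{3/2}$. By Theorem \ref{thm:And}, it turns the flow from $\Omega_t$ into a controlled flow, with $\Lambda$ independent of $t$. So Corollary \ref{cor:block} applies to $\Omega_t$ with $M$ in place of $N$. As long as $M\ge N^{1/6}$, its exceptional probabilities are negligible in $N$.

Fix $k$, and peel in blocks of the maximal allowed length $\lfloor M^{1-C_*\ep}\rfloor$, with a shorter last block. We compose the inner inclusions and the outer inclusions separately, each along its own deterministic sequence of times. The value of $M$ is halved after $\lesssim1$ blocks, and it can be halved only $C\log N$ times. So there are $\lesssim1$ blocks in total, each contributing an error $\lesssim N^{1/4}$.

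Let $t_1=t_*-N^{-5/6}$. We conclude that there is $e\lesssim N^{1/4}$ such that, w.o.p., for all $k\le\alpha Nt_*+2\alpha e$,
\[
K_k(\Omega)\subset\Omega_{\min\{(\mu k-e)_+/N,\ t_1\}},\qquad\Omega_{(\mu k+e)/N}\subset K_k(\Omega)\ \text{ if }\ \mu k+e\le Nt_1.
\]
The body $\Omega_{t_1}$ has area at most $CN^{1/4}/n$. So w.o.p.\ it contains $\lesssim N^{1/4}$ points, and hence at most that many layers. Together these facts give $\sup_\Omega|h_n-\alpha Nu|\lesssim N^{1/4}$ w.o.p. Since $\ep$ is arbitrary, the theorem follows. \qed

\subsection{Proof of Theorem \ref{thm:clt}}

We approximate the layers by a random sequence of smooth bodies, to which the martingale central limit theorem applies. Let $a=1/300$, and take $\ep$ much smaller than $a$. Let $r$ be the largest power of two not exceeding $N^{1-a}$. Put
\[
\tau=\mu r/N,\qquad t_j=j\tau,\qquad e=\lceil N^{1/4-9a/8}\rceil.
\]
We only use times $t_j\le\max_lu(z_l)<t_*$, so there are at most $CN^a$ blocks. Note that $\beta\le2N^{1/4-5a/4}$ and $N^ae=o(N^{1/4})$.

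Let $\mathcal U(t,t')$ be the solution operator of the linearized flow $w_t=\frac13V^4(w_{\theta\theta}+w)$, and let $\Gamma$ be its kernel. By standard parabolic theory, $\mathcal U$ is bounded on each $C^k$, and the kernel satisfies
\[
\Gamma\le C(t-t')^{-1/2},\qquad|\partial_{\theta'}\Gamma|\le C(t-t')^{-1},\qquad\int\Gamma\,d\theta'\le C.
\]
Moreover, suppose a body has support function $s(\cdot,t')-w/N$ with $\|w\|_{C^{21}}\le\sqrt N$. Then it generates a controlled flow, whose support function at time $t$ is
\begin{equation}\label{eq:linflow}
s(\cdot,t)-N^{-1}\mathcal U(t,t')w+O(N^{-1}).
\end{equation}

\emph{Step 1: smooth bodies.} Let $\varphi$ be an even mollifier on $S^1$ of width $N^{-3a}$. Set $w_0=0$. Given $w_j$, let $B_j$ be the body with support function $s(\cdot,t_j)-w_j/N$. Let $\chi_j$ be the function $\chi$ of Proposition \ref{prop:block} for $r$ layers of $B_j$, and define
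\[
w_{j+1}=\mathcal U(t_{j+1},t_j)w_j+\varphi*\chi_j+e.
\]
We stop the construction, and set all later $\chi_i$ to zero, if Proposition \ref{prop:block}(a) ever fails. Until then
\[
\|w_j\|_{C^{21}}\lesssim N^{a+1/4+63a},\qquad|\chi_j-\varphi*\chi_j|\lesssim\beta+N^{1/4-3a/2}.
\]
The first bound is below $\sqrt N$, and the second is $o(e)$. By \eqref{eq:linflow},
\begin{equation}\label{eq:inside}
N\big(s_{K_r(B_j)}-s_{B_{j+1}}\big)=e+o(e).
\end{equation}
In particular $B_{j+1}\subset\inte K_r(B_j)$. Let $\mathcal F_j$ be generated by the first $r$ layers of each of $B_0,\dots,B_{j-1}$. By the Markov property, $X\cap B_j$ is a Poisson process given $\mathcal F_j$. So Proposition \ref{prop:block} applies conditionally at every step, and the construction is stopped only with negligible probability.

By \eqref{eq:inside}, $K_r(B_j)$ lies in the $2e/N$ neighborhood of $B_{j+1}$. The Markov property, monotonicity and Corollary \ref{cor:block} for that neighborhood give an integer $e'\le Ce$ such that $K_{r+e'}(B_j)\subset B_{j+1}$ w.o.p. By induction,
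\begin{equation}\label{eq:sandwich}
K_{j(r+e')}(\Omega)\subset B_j\subset K_{jr}(\Omega).
\end{equation}

\emph{Step 2: reduction to a sum.} Let $z$ be one of the points $z_l$. Let $j=j(z)$ be the last index with $t_j\le u(z)-N^{-a/8}$. By \eqref{eq:sandwich},
\[
h_n(z)=\alpha Nt_j+h_{B_j}(z)+o(N^{1/4}).
\]
By \eqref{eq:linflow}, the flow from $B_j$ reaches $z$ after time
\[
u(z)-t_j-\frac{(\mathcal U(u(z),t_j)w_j)(\theta(z))}{N\,V(\theta(z),u(z))}+O(N^{-1}).
\]
This time is $O(N^{-a/8})$. So by Corollary \ref{cor:block}, $h_{B_j}(z)$ equals $\alpha N$ times this time, with an error $\lesssim N^{(1-a/8)/4}$.

Put $\Gamma_z(\theta,t)=\Gamma(\theta(z),u(z);\theta,t)/V(\theta(z),u(z))$ for $t<u(z)$, and $\Gamma_z=0$ otherwise. Expanding $w_j$, we get w.o.p.
\begin{equation}\label{eq:sum}
h_n(z)-\alpha Nu(z)=-\alpha\sum_{i<j(z)}\int\big(\varphi*\Gamma_z(\cdot,t_{i+1})\big)\,\chi_i\,d\theta+o(N^{1/4}).
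\end{equation}

\emph{Step 3: the limit.} Take a linear combination of \eqref{eq:sum} over $l$, with coefficients $c_l$. The sum becomes $\sum_iD_i$, where $D_i=\int\phi_i\chi_i\,d\theta$. The functions $\phi_i$ are deterministic, with $\|\phi_i\|_{L^1}\le C$ and $\|\phi_i\|_{C^1}\le CN^{a/8}$. Proposition \ref{prop:block}(a) and (b) give
\[
|D_i|\lesssim r^{1/4}\ \text{ w.o.p.},\qquad\sum_i|\E[D_i\mid\mathcal F_i]|\lesssim N^a\beta.
\]
Both bounds are $o(N^{1/4})$. The speed of the flow from $B_i$ differs from $V$ by $o(1)$. So Proposition \ref{prop:block}(c) gives, w.o.p.,
\[
N^{-1/2}\sum_i\Var(D_i\mid\mathcal F_i)=\alpha\sigma_0^2(1+o(1))\sum_i\tau\int\phi_i^2V^4\,d\theta+o(1).
\]
We have $\int\Gamma_z^2\,d\theta\le C(u(z)-t)^{-1/2}$, which is integrable in $t$. Hence the Riemann sum converges to
\[
\iint\Big(\sum_lc_l\Gamma_{z_l}\Big)^2V^4\,d\theta\,dt=\Var\sum_lc_l\Xi(z_l).
\]
The martingale central limit theorem \cite[Corollary 3.1]{HH} now proves the convergence, with $\sigma^2=\alpha^3\sigma_0^2$.

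It remains to show that $\sigma>0$. Suppose $\sigma=0$. Then $h_n(z)=\alpha n^{2/3}u(z)+o(n^{1/6})$ in probability. Replacing $n$ by $n+\sqrt n$ shifts this centering by $(\frac23\alpha u(z)+o(1))n^{1/6}$. So the total variation distance between the Poisson processes on $\Omega$ with these two intensities tends to one. But that distance equals the distance between the two numbers of points, which stays bounded away from one. This contradiction completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{And} B.~Andrews. Contraction of convex hypersurfaces by their affine normal. \emph{J. Differential Geom.}, 43:207--230, 1996.

\bibitem{ACS} S.~Armstrong, P.~Cardaliaguet, and P.~Souganidis. Error estimates and convergence rates for the stochastic homogenization of Hamilton--Jacobi equations. \emph{J. Amer. Math. Soc.}, 27:479--540, 2014.

\bibitem{AFK} S.~Armstrong, S.~J. Ferguson, and T.~Kuusi. Higher-order linearization and regularity in nonlinear homogenization. arXiv:1910.03987.

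\bibitem{AKM} S.~Armstrong, T.~Kuusi, and J.-C. Mourrat. \emph{Quantitative Stochastic Homogenization and Large-Scale Regularity}. Springer, 2019.

\bibitem{ArL} S.~Armstrong and J.~Lin. Optimal quantitative estimates in stochastic homogenization for elliptic equations in nondivergence form. \emph{Arch. Ration. Mech. Anal.}, 225:937--991, 2017.

\bibitem{AL} M.~Avellaneda and F.-H. Lin. Compactness methods in the theory of homogenization II: Equations in non-divergence form. \emph{Comm. Pure Appl. Math.}, 42:139--172, 1989.

\bibitem{Barnett} V.~Barnett. The ordering of multivariate data. \emph{J. Roy. Statist. Soc. Ser. A}, 139:318--355, 1976.

\bibitem{Caf} L.~A. Caffarelli. Interior a priori estimates for solutions of fully non-linear equations. \emph{Ann. of Math.}, 130:189--213, 1989.

\bibitem{CS} J.~Calder and C.~K. Smart. The limit shape of convex hull peeling. \emph{Duke Math. J.}, 169:2079--2124, 2020.

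\bibitem{CQ1} P.~Calka and G.~Quilan. Limit theory for the first layers of the random convex hull peeling in the unit ball. arXiv:2206.09631.

\bibitem{CQ2} P.~Calka and G.~Quilan. Limit theory for the first layers of the random convex hull peeling in a simple polytope. arXiv:2410.05868.

\bibitem{CC} B.~Cook and J.~Calder. Rates of convergence for the continuum limit of nondominated sorting. arXiv:2006.05953.

\bibitem{Dalal} K.~Dalal. Counting the onion. \emph{Random Structures Algorithms}, 24:155--165, 2004.

\bibitem{EW} S.~F. Edwards and D.~R. Wilkinson. The surface statistics of a granular aggregate. \emph{Proc. Roy. Soc. London Ser. A}, 381:17--31, 1982.

\bibitem{EK} S.~N. Ethier and T.~G. Kurtz. \emph{Markov Processes: Characterization and Convergence}. Wiley, 1986.

\bibitem{GO} A.~Gloria and F.~Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.}, 39:779--856, 2011.

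\bibitem{HH} P.~Hall and C.~C. Heyde. \emph{Martingale Limit Theory and Its Application}. Academic Press, 1980.

\bibitem{KM} S.~Karlin and J.~McGregor. Coincidence probabilities. \emph{Pacific J. Math.}, 9:1141--1164, 1959.

\bibitem{LP} G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2017.

\bibitem{Ob} A.~M. Oberman. The convex envelope is the solution of a nonlinear obstacle problem. \emph{Proc. Amer. Math. Soc.}, 135:1689--1694, 2007.

\bibitem{ST} G.~Sapiro and A.~Tannenbaum. On affine plane curve evolution. \emph{J. Funct. Anal.}, 119:79--120, 1994.

\bibitem{Savin} O.~Savin. Small perturbation solutions for elliptic equations. \emph{Comm. Partial Differential Equations}, 32:557--578, 2007.

\bibitem{Wang} Y.~Wang. Small perturbation solutions for parabolic equations. \emph{Indiana Univ. Math. J.}, 62:671--697, 2013.

\end{thebibliography}
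\end{document}
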